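\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\sD}{\mathscr D}
\newcommand{\sV}{\mathscr V}
\newcommand{\e}{\mathsf e}
\newcommand{\p}{\mathsf p}
\newcommand{\s}{\mathsf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\go}{\rightsquigarrow}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Asymptotic completeness in two dimensions]{Asymptotic completeness for massive quantum field theories in two space-time dimensions}
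\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness at all energies for local relativistic quantum field theories in $1+1$ dimensions that have a mass gap, the split property for wedges and a stress-energy tensor, and in which no second vacuum can be reached with finite energy. We assume neither weak coupling nor integrability, and the existence of particles is part of the conclusion. The proof adapts the version of the Enss method due to Black and Malinovitch. A state orthogonal to all scattering states is shown to spread sublinearly, and this forces it to have pure point mass spectrum.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Does every state of a massive quantum field theory eventually resolve into freely moving particles? This paper gives a positive answer in two space-time dimensions, under structural assumptions that mention neither particles nor scattering.

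\subsection{Motivation and prior work}
If a local theory has one-particle states, Haag--Ruelle theory builds multiparticle scattering states from them \cite{Haag}. The theory is \emph{asymptotically complete} if these span the Hilbert space. Generalized free fields show that this does not follow from locality, covariance and a mass gap. In 1965, Haag and Swieca \cite{HS} proposed that the missing assumption is a restriction on the number of local degrees of freedom. Their proposal led to the nuclearity conditions, which imply the split property \cite{BW,DL}. Buchholz \cite{Bu} proposed to use a stress-energy tensor as well. Deriving completeness from assumptions of this kind is a long-standing open problem; see \cite{BS,DG,Haag}.

The general results known to us are partial. Under a regularity condition, a stress-energy tensor yields nontrivial asymptotic functionals \cite{Dy10}. Dybalski and G\'erard \cite{DG} proved that certain products of Araki--Haag detectors converge and have their ranges in the scattering states, which gives a criterion for completeness. Kruse \cite{Kr} proved convergence of single detectors below the three-particle threshold. Both assume an isolated mass shell, and neither excludes states that the detectors miss.

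Completeness itself is known in special situations. These include the two- and three-particle regions of weakly coupled $P(\varphi)_2$ models \cite{SZ,CD}, a class of models with factorizing scattering matrix \cite{Le}, and massless chiral theories \cite{DT}. To our knowledge, no earlier theorem derives completeness of a massive theory from general local assumptions.

\subsection{Model and results}
Let $U$ be a continuous unitary representation of the proper orthochronous Poincar\'e group of $\R^{1+1}$ on a separable Hilbert space $\cH$, with an invariant unit vector $\Omega$. Write $U(t,x)=e^{i(tH-xP)}$, $\alpha_z(A)=U(z)AU(z)^*$ and $\alpha_t=\alpha_{(t,0)}$. We assume the following.

\begin{enumerate}[label=(H\arabic*)]
\item \emph{Mass gap.} We have $H\ge|P|$, and $M=(H^2-P^2)^{1/2}\ge1$ on $\cH'=\Omega^\perp$. The value $1$ is a choice of units.
\item \emph{Locality.} There is a boost invariant von Neumann algebra $\mathcal R$ with $\alpha_{(t,x)}(\mathcal R)\subset\mathcal R$ for $x\ge|t|$. Set
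\[
\cA((a,\infty))=\alpha_{(0,a)}(\mathcal R),\qquad \cA((-\infty,b))=\alpha_{(0,b)}(\mathcal R'),
\]
and let $\cA((a,b))$ be their intersection. The vector $\Omega$ is cyclic for $\cA(I)$ for some bounded interval $I$.
\item \emph{Split property for wedges.} For some $d>0$ there is a type I factor $\mathcal N$ with $\cA((-\infty,0))\subset\mathcal N\subset\cA((-\infty,d))$.
\item \emph{Stress-energy tensor.} There is a hermitian, Poincar\'e covariant tensor field $T^{\mu\nu}=T^{\nu\mu}$ with $\partial_\mu T^{\mu\nu}=0$ and zero vacuum expectation. It obeys polynomial energy bounds, in the sense that $(f,u)\mapsto T^{\mu\nu}(f)u$ is continuous from $\mathcal S(\R^2)\times C^\infty(H)$ to $C^\infty(H)$. For real $f$ supported in the double cone over $I$, the closure of $T^{\mu\nu}(f)$ is self-adjoint and affiliated with $\cA(I)$. For local $A$, and with $(P^0,P^1)=(H,P)$,
\[
\int[\alpha_{(0,x)}(T^{0\mu}(f)),A]\,dx=\Big(\int f\Big)[P^\mu,A]\quad\text{as forms on }C^\infty(H).
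\]
\item \emph{No second vacuum.} Suppose that a state on the local operators is invariant under space translations and is a weak$^*$ limit of density matrices of energy at most $E$, for some $E<\infty$. Then it equals $\omega=\ip{\Omega}{\,\cdot\,\Omega}$.
\end{enumerate}
Here an operator is \emph{local} if it lies in $\cA(I)$ for a bounded $I$. To a union of intervals we assign the algebra generated by those of its components. Condition (H3) is a standard assumption for massive theories in two dimensions \cite{Mu}, and it follows from modular nuclearity \cite{BL}. Condition (H5), a property of the kind studied in \cite{Dy08}, excludes kink--antikink pairs.

Let $\cH_1\subset\cH'$ be the closed span of the eigenvectors of $M$ in $\cH'$. Let $\cH_1(I)$ be its spectral subspace for velocities $P/H\in I$, and let $\Gamma(\cH_1)$ be the symmetric Fock space, with vacuum $\Omega_0$. We say that $A_t$ \emph{creates $u$ in $I$} if
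\[
A_t\in\alpha_t(\cA(tI)),\qquad \|A_t\|\text{ is polynomially bounded},\qquad A_t\Omega\to u\quad(t\to\infty).
\]

\begin{theorem}\label{main}
Assume \textup{(H1)--(H5)}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Existence)} There is a unique isometry $W^+:\Gamma(\cH_1)\to\cH$ with $W^+\Omega_0=\Omega$ and
\begin{equation}\label{HR}
W^+a^*(u_1)\cdots a^*(u_n)\Omega_0=\lim_{t\to\infty}A_{1,t}\cdots A_{n,t}\Omega
\end{equation}
whenever $I_1,\dots,I_n$ are bounded open intervals with disjoint closures, $u_j\in\cH_1(I_j)$ has bounded energy, and $A_{j,t}$ creates $u_j$ in $I_j$. It intertwines the translations.
\item \textup{(Completeness)} $\Ran W^+=\cH$.
\end{enumerate}
\end{theorem}

\begin{remark}
Reversing time gives the same result for the incoming operator $W^-$. Hence the scattering operator $(W^+)^*W^-$ is unitary, and a theory with $\cH\ne\mathbb C\Omega$ must contain stable particles. For isolated mass shells, Haag--Ruelle creation operators are of the above form up to rapidly decaying errors, so $W^\pm$ are the usual wave operators. Embedded mass shells are allowed.
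\end{remark}

\begin{remark}
The theorem is axiomatic. We do not verify its hypotheses for $P(\varphi)_2$ or any other non-integrable model, and we make no claim in higher dimensions.
\end{remark}

\subsection{Methodology: the Enss method without spectral information}
The method of Enss \cite{En78} starts from a state in the continuous subspace, which leaves compact sets by the RAGE theorem. Black and Malinovitch \cite{BM} observed that one can start instead from any state orthogonal to the range of the wave operator. They decompose it with positive-operator-valued phase space observables, and orthogonality removes the outgoing part. For potentials concentrated near a subspace, what remains is a state that moves away from the subspace sublinearly.

This idea suits our problem, since we know nothing about the mass spectrum in advance. Our phase space observables come from an isometry that cuts a state of bounded energy into a bounded number of \emph{fragments}. Each fragment has a position $x_j$, an energy $H_j$ and a momentum $P_j$. The part of the subspace in \cite{BM} is played by the diagonal $x_1=\dots=x_n$. We show that a state orthogonal to $\Ran W^+$ stays within $o(t)$ of the diagonal, and then that such a state has countable mass spectrum.

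The dynamics is controlled through the stress-energy tensor. The key estimate says that the time-averaged pressure in the rest frame is nonnegative up to a power-law error. It takes the place of the vector field of Graf \cite{Gr} in $N$-body theory. Our use of propagation observables follows \cite{SS,Gr,De}.

\subsection*{Outline of paper}
Section \ref{defs} states the decomposition into fragments. Section \ref{prop} proves the propagation estimates. Sections \ref{exist} and \ref{compl} prove parts (i) and (ii) of Theorem \ref{main}, and Section \ref{ex} discusses examples. Appendix \ref{app} proves the results of Section \ref{defs} and is independent of the sections in between.

\section{Definitions and Results}\label{defs}
\subsection{Notation and Conventions}
\begin{itemize}
\item Inner products are antilinear in the first argument, and $P_\Omega$ is the projection onto $\Omega$.
\item $1_E$ is the projection onto energies at most $E$, and $\cH_E=1_E\cH$. The symbol $\cH_1$ always means the one-particle space.
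\item On tensor powers of $\cH$, $A^{(j)}$ acts in the $j$th factor, $H_j=H^{(j)}$, $P_j=P^{(j)}$, $\bH=\sum H_j$ and $\bP=\sum P_j$. There $1_E$ and $\alpha_t$ refer to $\bH$, and $\Omega^\otimes$ is the product of the vacua.
\item $I^r$ is the $r$-neighborhood of $I$, and $\one$ is the constant function.
\item $O(r^{-\infty})$ means $O(r^{-N})$ for every $N$. Implicit constants may depend on energy bounds and on fixed cutoff functions. So may the exponent $\delta>0$, which can decrease from line to line.
\item $P^2/H$ is defined to be $0$ on $\Omega$. By (H1) it is a smooth function of $(H,P)$.
\item By the Stone--von Neumann theorem, $\cH'=L^2(\R,d\theta;\mathcal K)$. Here $M$ acts on $\mathcal K$, $(H,P)=M(\cosh\theta,\sinh\theta)$, and boosts translate $\theta$. In particular, $P/H$ has no eigenvalues on $\cH'$.
\end{itemize}

\subsection{Definition of the densities}\label{dens}
Fix a real $\rho\in\mathcal S(\R^2)$ with integral $1$ and Fourier transform supported in the disc of radius $\frac12$. Put
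\[
\e=T^{00}(\rho),\qquad \p=T^{01}(\rho),\qquad \s=T^{11}(\rho).
\]
Let $C$ be any of these, and let $C_x=\alpha_{(0,x)}(C)$. Then $C\Omega=0$ and $C\cH_E\subset\cH_{E+1}$. There are self-adjoint $C^{[r]}\in\cA((-r,r))$ with
\begin{equation}\label{al}
\|C^{[r]}\|\le r,\qquad \|(C-C^{[r]})1_E\|=O(r^{-\infty}).
\end{equation}
Indeed, cut $\rho$ off smoothly to the double cone over $(-r,r)$, call the resulting operator $T_r$, and let $C^{[r]}=T_r1(|T_r|\le r)$. Then $\|(T_r-C^{[r]})1_E\|\le r^{1-k}\|T_r^k1_E\|\lesssim r^{1-k}$ for every $k$.

It follows from \eqref{al} that
\begin{equation}\label{far}
\|1_EC_xX\Omega\|=O(r^{-\infty})\|X\|\quad\text{if $X$ commutes with }\cA((x-r,x+r)).
\end{equation}
Write $C(g)=\int g(x)C_x\,dx$.

\begin{proposition}\label{L1}
For bounded $g$ of compact support, $\|C(g)1_E\|\lesssim\|g\|_\infty$.
\end{proposition}

By \eqref{far} and the density of local vectors, $C(g)$ then extends to all bounded $g$ with the same bound. Bounded pointwise convergence of $g$ gives strong convergence of $C(g)$ on $\cH_E$. By (H4),
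\begin{equation}\label{cons}
\e(\one)=H,\qquad \p(\one)=P,\qquad i[H,\e(g)]=\p(g'),\qquad i[H,\p(g)]=\s(g').
\end{equation}
For $\tau\ge0$ we set
\[
\bar C=\int_0^1\alpha_{\lambda\tau}(C)\,d\lambda,\qquad S_\tau=\bar\s(\one),\qquad \sigma_\tau=S_\tau-P^2/H.
\]
We call $\sigma_\tau$ the \emph{internal pressure}. It commutes with $P$, and
\begin{equation}\label{comm}
\|[f(H,P),\sigma_\tau]1_E\|\lesssim\tau^{-1}\quad\text{for smooth }f.
\end{equation}

\subsection{The Enss decomposition}
From now on $\ell$ is a large integer.

\begin{lemma}\label{cut}
Remove $k$ disjoint closed intervals of length $\ell$ from $\R$, and let $B_0<\dots<B_k$ be the remaining components. There is a unitary $V:\cH\to\cH^{\otimes(k+1)}$ with
\[
VAV^*=A^{(j)}\quad(A\in\cA(B_j)),\qquad \|V\Omega-\Omega^\otimes\|=k\,O(\ell^{-\infty}).
\]
Let $V_a$ be this unitary for the single interval $[a,a+\ell]$, and let $\bar V_a=\ell^{-9}\sum_{0\le i<\ell^9}V_{a+100\ell i}$. Then for $\chi\in C_c^\infty$,
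\begin{equation}\label{avcut}
\|(\bar V_a\chi(H)-\chi(\bH)\bar V_a)1_E\|\lesssim\ell^{-4}.
\end{equation}
\end{lemma}

For $X\in\cA(\bigcup B_j)$ we write $X^\otimes=VXV^*$. This operator does not depend on the choice of $V$. Applying a functional $\ip{y}{\,\cdot\,\Omega}$ to some of the factors of $X^\otimes$ gives a \emph{slice} of $X$. A slice is localized in the remaining intervals and has norm at most $\|y\|\|X\|$.

A \emph{fragment space} is a finite direct sum $\mathfrak F=\bigoplus_\kappa(\cH')^{\otimes n(\kappa)}$ in which each summand carries real numbers $x_1,\dots,x_n$. The operators $n,x_j,H_j,P_j$ commute. Since $H_j\ge1$, we have $n\le E$ on $1_E\mathfrak F$.

For a real $\chi\in C_c^\infty$, write $\hat A=\chi(H)A\chi(H)$ on $\cH$ and $\hat{\mathbb A}=\chi(\bH)\mathbb A\chi(\bH)$ on $\mathfrak F$. Given an isometry $\sD:\cH\to\mathfrak F$, the notation $A\go\mathbb A$ means that
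\[
\|(\sD\hat A-\hat{\mathbb A}\sD)1_E\|\lesssim\ell^{-1}\quad\text{for every $E$ and $\chi$}.
\]

\begin{theorem}\label{dec}
For every large $\ell$ and every $R<\infty$ there are a fragment space and an isometry $\sD:\cH\to\mathfrak F$ with the following properties. For smooth $f$, we have $f(H,P)\go f(\bH,\bP)$. If $0\le\tau\le\ell/2$, $|g|\lesssim1$, $|g'|\lesssim\ell^{-11}$ and $\supp g'\subset[-R,R]$, then
\[
\bar\e(g)\go\sum_jg(x_j)H_j,\qquad \bar\p(g)\go\sum_jg(x_j)P_j,\qquad \bar\s(g)\go\sum_jg(x_j)S_\tau^{(j)}.
\]
The constants do not depend on $R$.
\end{theorem}

Our phase space observables are the operators $\sD^*\Pi\sD$, where $\Pi$ is a joint spectral projection of $n,x_j,H_j,P_j$. We use the theorem in two ways. First, the approximate intertwining passes to products of hatted operators and, by Duhamel's formula, to smooth functions of self-adjoint ones. Second, for $u\in\cH_E$ and $u'=1_{E+1/4}\sD u$,
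\begin{equation}\label{use}
\|\sD u-u'\|+\|\sD Au-\mathbb Au'\|\lesssim\ell^{-1}\|u\|.
\end{equation}

We also need two facts about localized vectors.

\begin{lemma}\label{loc}
Let $G$ be an interval of length at most $\ell^{200}$, or the exterior of one. Let $0\le g\le1$ equal $1$ within distance $\ell^{11}$ of $\R\setminus G$. Suppose that $|g'|\lesssim\ell^{-11}$ and that $g'$ is supported within distance $\ell^{200}$ of $\partial G$. Then for each $u\in\cH_E$ there is $X\in\cA(G)$ with
\[
\|X\|\le2\|u\|,\qquad \|u-X\Omega\|\lesssim\|\e(g)u\|+\ell^{-1}\|u\|.
\]
\end{lemma}

\begin{lemma}\label{cpt}
For bounded $I$, the set $\{1_EA\Omega:A\in\cA(I),\ \|A\|\le1\}$ is precompact.
\end{lemma}

\section{Propagation Estimates}\label{prop}
\subsection{Positivity of the pressure}
The next proof combines induction on the energy with a bilinear virial identity. Identities of this type are familiar from dispersive equations \cite{PV}.

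\begin{proposition}\label{press}
For each $E$ there are $K,\delta>0$ such that $\sigma_\tau\ge-K\tau^{-\delta}$ as a form on $\cH_E$, for all $\tau\ge1$.
\end{proposition}

\begin{proof}
This is trivial for $E<1$. Assume it for $E-\frac12$. Let bars denote averages over time $\ell/2$, and put
\[
D(g)=\re\big[\bar\e(g)^*\bar\s(g)-\bar\p(g)^*\bar\p(g)\big].
\]
Let $g(x)=e^{ikx}$ with $k=\ell^{-11}$. Let $g_R$ be continuous, equal to $g$ on $[-R,R]$, and constant on either side. Write $g_R(x_j)=e^{i\vartheta_j}$.

Take a unit vector $u\in\cH_E$. By \eqref{use}, $\ip{u}{(D(\one)-D(g_R))u}$ is within $O(\ell^{-1})$ of the expectation in $u'$ of
\[
\sum_{i<j}\big(1-\cos(\vartheta_i-\vartheta_j)\big)\Big[H_i\sigma_{\ell/2}^{(j)}+H_j\sigma_{\ell/2}^{(i)}+H_iH_j\Big(\frac{P_i}{H_i}-\frac{P_j}{H_j}\Big)^2\Big].
\]
The diagonal terms have cancelled, so only summands with $n\ge2$ contribute. On these, each fragment of $u'$ has energy at most $E-\frac34$, and the inductive hypothesis applies. Letting $R\to\infty$, we obtain on $\cH_E$
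\begin{equation}\label{virial}
\re(HS_{\ell/2})-P^2=D(\one)\ge D(g)-O(\ell^{-\delta}).
\end{equation}

By \eqref{cons},
\[
i[H,\bar\e(g)^*\bar\p(g)]=ik\big[\bar\e(g)^*\bar\s(g)-\bar\p(g)^*\bar\p(g)\big].
\]
So the average of $\alpha_t(D(g))$ over $[0,\tau]$ is $O(\ell^{11}/\tau)$ on $\cH_E$. The average of $\alpha_t(S_{\ell/2})$ is $S_\tau+O(\ell/\tau)$. Choose $\ell=\lfloor\tau^{1/12}\rfloor$ and average \eqref{virial}. This gives $\re(HS_\tau)-P^2\ge-O(\tau^{-\delta})$. Now apply this inequality to $H^{-1/2}u$ with $u\in\cH_E\cap\cH'$, and use \eqref{comm}.
\end{proof}

\subsection{Propagation observables}
For large $t$ we fix the scales
\[
\ell=\lfloor t^{1/100}\rfloor,\qquad \tau=t^{1/200},\qquad R=t^2,
\]
and put $\sD_t=\sD e^{-itH}$ and $v_j=x_j/t$. For a function $g(v)$, write $C[g](t)=\alpha_t(C(g(\cdot/t)))$. For real $\phi,\gamma$ with $\phi'',\gamma\in C_c^\infty$, define
\begin{gather*}
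Q^0_\phi=\e[\phi-v\phi']+\p[\phi'],\qquad Q_\phi(t)=\int_0^1Q_\phi^0(t+\lambda\tau)\,d\lambda,\\
Y_\gamma=\bar\s[\gamma]-2\bar\p[v\gamma]+\bar\e[v^2\gamma].
\end{gather*}
By Proposition \ref{L1}, these operators are bounded on $\cH_E$ uniformly in $t$. By \eqref{cons},
\[
t\,\partial_tQ^0_\phi=\s[\phi'']-2\p[v\phi'']+\e[v^2\phi''].
\]
Replacing $t+\lambda\tau$ by $t$ in the weights changes them by $O(\tau/t)$. Hence on $\cH_E$,
\begin{equation}\label{dQ}
Q_\phi=Q_\phi^0+O(t^{-1/2}),\qquad \partial_tQ_\phi=t^{-1}Y_{\phi''}+O(t^{-3/2}).
\end{equation}
With respect to $\sD_t$, Theorem \ref{dec} gives
\begin{align}
Q_\phi&\go\mathbb Q_\phi=\sum_j\big[\phi(v_j)H_j+\phi'(v_j)(P_j-v_jH_j)\big],\label{Q}\\
Y_\gamma&\go\mathbb Y_\gamma=\sum_j\gamma(v_j)\big[\sigma_\tau^{(j)}+(P_j-v_jH_j)^2/H_j\big].\label{Y}
\end{align}

\begin{lemma}\label{pe}
Let $\gamma\ge0$. For each $E$ there are $K,\delta>0$ such that $Y_\gamma+Kt^{-\delta}\ge0$ as a form on $\cH_E$, and
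\[
\int^\infty\ip{u}{(Y_\gamma+Kt^{-\delta})u}\,\frac{dt}t\lesssim\|u\|^2\qquad(u\in\cH_E).
\]
Moreover, $\hat Q_\phi$ and $\chi_0(H)$, for $\chi_0\in C_c^\infty$, commute with $\hat Y_\gamma$ and with every $\hat Q_{\tilde\phi}$ up to $O(t^{-\delta})$.
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{Y} and Proposition \ref{press}. For the integral, take $\phi''=\gamma$ and integrate \eqref{dQ}. For the last statement, the corresponding operators on $\mathfrak F$ commute up to $O(\tau^{-1})$ by \eqref{comm}, and $\sD_t$ is an isometry.
\end{proof}

\section{Existence of the Wave Operators}\label{exist}
\subsection{Observables that detect a gap}
Fix $E\ge0$, $w\in\R$ and $\eps\in(0,1)$. Let $\chi_0\in C_c^\infty((-1,E+\frac12))$ be real and equal to $1$ on $[0,E+\frac14]$. Define hats with a function $\chi$ that equals $1$ on $\supp\chi_0$. Choose an integer $N>E+1$ and numbers $\eps/2=\eps_0<\dots<\eps_N=\eps$. Choose smooth nonnegative functions as follows.
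\begin{itemize}
\item For $1\le i\le N$, $\phi_i=1$ where $|v-w|\le\eps_{i-1}$, and $\phi_i=0$ where $|v-w|\ge\eps_i$.
\item $\phi_\pm=1$ where $\pm(v-w)\ge\eps$, and $\phi_\pm=0$ where $\pm(v-w)\le\eps/2$.
\item $f\in C_c^\infty((-1,1))$ with $f(0)=1$, and $h\in C_c^\infty((0,\infty))$ with $h=1$ on $[1,E+1]$.
\end{itemize}
Define
\begin{align*}
F_0(t)&=\chi_0(H)f(\hat Q_{\phi_1})\cdots f(\hat Q_{\phi_N})\chi_0(H),\\
F_1(t)&=\chi_0(H)h(\hat Q_{\phi_-})h(\hat Q_{\phi_+})f(\hat Q_{\phi_1})\cdots f(\hat Q_{\phi_N})\chi_0(H).
\end{align*}
The first operator asks that no fragment be near the ray $x=wt$. The second asks in addition for fragments on both sides of the ray.

Let $G_t=\{x:|x-wt|>\eps t/4\}$, and let $t_k=(1+\beta)^k$ with $\beta=\eps/(100+100|w|)$. Using the scale $\ell$ of time $t_k$, define contractions from $\cH$ to $\cH\otimes\cH$ by
\[
J(t)=J_k=e^{it_k\bH}\bar V_{wt_k}e^{-it_kH}\qquad(t_k\le t<t_{k+1}).
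\]
Let $t\in[t_k,t_{k+1}]$ and $X\in\cA(G_t)$. Then $\alpha_{t-t_k}(X)$ is localized at distance at least $\eps t_k/5$ from $wt_k$, while the cuts lie within $O(t^{1/10})$ of $wt_k$. So for large $k$,
\begin{equation}\label{J}
J_k\alpha_t(X)=\alpha_t(X^\otimes)J_k,\qquad J_k\Omega=\Omega^\otimes+O(t^{-\infty}),\qquad J_k^*\Omega^\otimes=\Omega+O(t^{-\infty}).
\end{equation}
The limit of $JF$ in the next proposition is an analogue of a Deift--Simon wave operator.

\begin{proposition}\label{DS}
Let $F=F_0$ or $F=F_1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every unit vector $u$ there is $X\in\cA(G_t)$ with $\|X\|\lesssim1$ and $F(t)u=\alpha_t(X)\Omega+O(t^{-\delta})$, uniformly in $u$.
\item The operators $F(t)$, $J(t)F(t)$ and $F(t)^*J(t)^*$ converge strongly as $t\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) On the range of $\chi_0(\bH)$ there are fewer than $N$ fragments. So on each summand, some annulus $\eps_{i-1}<|v-w|<\eps_i$ contains no $v_j$. For that $i$, \eqref{Q} shows that $\mathbb Q_{\phi_i}$ is the total energy of the fragments with $|v_j-w|\le\eps_{i-1}$. If some $|v_j-w|\le\eps/2$, this energy is at least $1$, and $f(\mathbb Q_{\phi_i})=0$.

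Theorem \ref{dec} therefore gives $\|\e[g]F\|\lesssim t^{-\delta}$ for smooth $g$ supported in $|v-w|\le\eps/2$. Take $g=1$ on $|v-w|\le\eps/3$ and apply Lemma \ref{loc} to $e^{-itH}F(t)u$.

(b) We use the inequality
\begin{equation}\label{sqrt}
\|A^{1/2}Z-ZB^{1/2}\|\lesssim\|Z\|^{1/2}\|AZ-ZB\|^{1/2}\qquad(A,B\ge0).
\end{equation}
It follows from $A^{1/2}=\pi^{-1}\int_0^\infty\lambda^{-1/2}A(A+\lambda)^{-1}d\lambda$.

Choose $\gamma\in C_c^\infty$ that vanishes for $|v-w|\le\eps/3$ and dominates all $|\phi_i''|$ and $|\phi_\pm''|$. By Lemma \ref{pe}, for suitable $K$ and $\delta$ the operator $\cY=\hat Y_\gamma+Kt^{-\delta}$ dominates $\pm\hat Y_{\phi''}$ for each of these functions $\phi$.

Write $f$ and $h$ as Fourier integrals and differentiate $F$ using \eqref{dQ}. Up to $O(t^{-3/2})$, the derivative is an absolutely convergent superposition of terms $t^{-1}Z_1\hat Y_{\phi''}Z_2$. Each $Z_i$ is a product of $\chi_0(H)$ and exponentials $e^{i\lambda\hat Q}$. It commutes with $\cY$ up to $O(t^{-\delta})$, with a constant that grows linearly in the parameters $\lambda$. By the Cauchy--Schwarz inequality and \eqref{sqrt},
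\begin{equation}\label{dF}
|\ip{y}{\partial_tF\,u}|\lesssim t^{-1}\big(\|\cY^{1/2}y\|+t^{-\delta}\|y\|\big)\big(\|\cY^{1/2}u\|+t^{-\delta}\|u\|\big).
\end{equation}
Lemma \ref{pe} now shows that $F(t)u$ is Cauchy.

Split $\gamma=\gamma_-+\gamma_+$ into its parts to the left and right of $w$, and put
\[
\cY_2=\chi(\bH)\big(Y_{\gamma_-}\otimes1+1\otimes Y_{\gamma_+}\big)\chi(\bH)+Kt^{-\delta}.
\]
Apply Lemma \ref{pe} in each factor. For suitable $K$ and $\delta$, we get $\cY_2\ge0$ and $\int^\infty\|\cY_2^{1/2}\Psi\|^2dt/t\lesssim\|\Psi\|^2$.

Let $E_1>\sup\supp\chi$ and $\tilde J=J1_{E_1}$, so that $JF=\tilde JF$. By \eqref{al}, \eqref{J} and \eqref{avcut}, we have $\tilde J\cY-\cY_2\tilde J=O(t^{-\delta})$. Then \eqref{sqrt} gives
\[
\|\cY^{1/2}\tilde J^*\Psi\|\le\|\cY_2^{1/2}\Psi\|+O(t^{-\delta})\|\Psi\|.
\]
At the jump times, (a) and \eqref{J} give $\|(J_k-J_{k-1})F(t_k)\|\lesssim t_k^{-\delta}$, which is summable. Integrate \eqref{dF} with $y=\tilde J^*\Psi$. For $t'>t$ we find
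\[
|\ip{\Psi}{(J(t')F(t')-J(t)F(t))u}|\lesssim\nu_t(\Psi)\nu_t(u),
\]
where $\nu_t(u)^2=\int_t^\infty\|\cY^{1/2}u\|^2ds/s+t^{-\delta}\|u\|^2$, and $\nu_t(\Psi)$ is defined in the same way with $\cY_2$. Each factor is bounded by a multiple of the norm of its argument and tends to $0$. Thus $JF$ and its adjoint both converge strongly.
\end{proof}

\subsection{Construction of the scattering states}
The first lemma is the known time-averaged Haag--Ruelle construction; compare \cite{Dy05}.

\begin{lemma}\label{onep}
Let $I$ be a bounded open interval. The vectors of bounded energy in $\cH_1(I)$ that can be created in $I$ are dense in $\cH_1(I)$.
\end{lemma}

\begin{proof}
Let $\mu\ge1$ be an eigenvalue of $M$, and let $\epsilon(q)=(\mu^2+q^2)^{1/2}$. Let $A$ be local, and let $b\in C_c^\infty$ satisfy $\epsilon'(\supp b)\subset I'\Subset I$ with $I'$ open. The vectors $u=b(P)1_{\{\mu\}}(M)A\Omega$ are total in $\cH_1(I)$. Put
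\[
b_s(x)=\frac1{2\pi}\int b(q)e^{iqx-is\epsilon(q)}dq,\qquad A_t=t^{-1/2}\int_t^{t+\sqrt t}\!\int_{sI'}b_s(x)\alpha_{(s,x)}(A)\,dx\,ds.
\]
Then $A_t\in\alpha_t(\cA(tI))$ for large $t$, and $\|A_t\|$ is polynomially bounded. By non-stationary phase, $A_t\Omega$ differs by $O(t^{-\infty})$ from the average of $e^{is(H-\epsilon(P))}b(P)A\Omega$ over $[t,t+\sqrt t]$. This average tends to $u$ by the spectral theorem.
\end{proof}

\begin{lemma}\label{prod}
Let $I_-<I_+$ be bounded intervals at positive distance. If $A_t^\pm$ create vectors $u_\pm$ of bounded energy in $I_\pm$, then $\Phi_t=A_t^-A_t^+\Omega$ converges to a vector of bounded energy.
\end{lemma}

\begin{proof}
Let $E$ bound the energy of $u_-\otimes u_+$, and choose $[w-2\eps,w+2\eps]$ between the two intervals. By \eqref{J}, for each fixed $z$,
\[
U(z)\Phi_t=J(t)^*\big(U(z)u_-\otimes U(z)u_+\big)+o(1).
\]
Integrating in time gives $\chi_0(H)\Phi_t=\Phi_t+o(1)$. By \eqref{far}, $\chi(H)Q_{\phi_i}\Phi_t\to0$. Hence $\hat Q_{\phi_i}\Phi_t\to0$, and $f(\hat Q_{\phi_i})\Phi_t=\Phi_t+o(1)$. Therefore
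\[
\Phi_t=F_0(t)^*\Phi_t+o(1)=F_0(t)^*J(t)^*(u_-\otimes u_+)+o(1).
\]
The right side converges by Proposition \ref{DS}, and its limit lies in $\cH_{E+1/2}$.
\end{proof}

\begin{proof}[Proof of part \textup{(i)} of Theorem \ref{main}]
Fix a finite family of intervals as in the theorem. The limits \eqref{HR} exist by Lemma \ref{prod} and induction on $n$.

Suppose that $B_{j,t}$ creates $y_j$ in $I_j$. Apply Lemma \ref{cut} with cuts between the intervals $tI_j$. This gives
\[
\ip{A_{1,t}\cdots A_{n,t}\Omega}{B_{1,t}\cdots B_{n,t}\Omega}\to\prod_j\ip{u_j}{y_j}.
\]
Here any of the operators may be the identity, which creates $\Omega$. By Lemma \ref{onep}, \eqref{HR} thus defines an isometry on the subspace $\bigotimes_j(\mathbb C\oplus\cH_1(I_j))$ of $\Gamma(\cH_1)$.

These isometries are compatible. Given finitely many families, subdivide at all their endpoints and shrink the pieces slightly. A product vector from any of the families is a limit of sums of product vectors from such refinements, and on these the definitions agree. Since $P/H$ has no eigenvalues, the subspaces are total in $\Gamma(\cH_1)$. This defines $W^+$.

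Finally, $\alpha_z(A_{j,t})$ creates $U(z)u_j$ in a slightly larger interval, so $W^+$ intertwines the translations.
\end{proof}

\section{Proof of part (ii) of Theorem \ref{main}: Asymptotic completeness}\label{compl}
We show by induction that $\cH_E\subset\Ran W^+$ for all $E$. This is clear for $E<1$. Assume from now on that $\cH_{E-1/2}\subset\Ran W^+$, and put
\[
\cH_{\mathrm{sur}}=\cH_E\cap(\Ran W^+)^\perp.
\]
Since $\Ran W^+$ reduces the translations, it suffices to show that $\cH_{\mathrm{sur}}=\{0\}$.

\subsection{Step 1: States in $\cH_{\mathrm{sur}}$ stay near the diagonal}
\begin{lemma}\label{diag}
Let $\psi\in\cH_{\mathrm{sur}}$ and $\eta>0$. Let $\Pi_\eta$ project onto the summands of $\mathfrak F$ on which $|v_j|\le2$ and $|v_i-v_j|\le\eta$ for all $i,j$. Then $\|(1-\Pi_\eta)\sD_t\psi\|\to0$.
\end{lemma}

\begin{proof}
Fix $w$ and $\eps$. Let $u=\lim F_1(t)\psi$ and $\Psi=\lim J(t)F_1(t)\psi$. We first show that $u\in\Ran W^+$. By Proposition \ref{DS} and \eqref{J}, there are uniformly bounded $X_t\in\cA(G_t)$ with
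\[
\alpha_t(X_t)\Omega\to u,\qquad \alpha_t(X_t^\otimes)\Omega^\otimes\to\Psi.
\]
So $\|\Psi\|=\|u\|$. By \eqref{avcut}, $\Psi$ has energy at most $E+\frac12$.

\emph{Neither factor of $\Psi$ is the vacuum.} Let $X_t'$ be the slice of $X_t$ by $\omega$ in the left factor. Then
\[
\|(P_\Omega\otimes1)\Psi\|^2=\lim\ip{\alpha_t(X_t')\Omega}{F_1(t)\psi}.
\]
Up to $O(t^{-\infty})$, the vector $\chi_0(H)\alpha_t(X'_t)\Omega$ has the form $\alpha_t(X)\Omega$, with $X$ bounded and localized in $(wt,\infty)$. By \eqref{far}, $\hat Q_{\phi_-}$ annihilates this vector asymptotically, and so does $h(\hat Q_{\phi_-})$. The limit is therefore $0$. The right factor is treated in the same way, since the factors of $F_1$ commute asymptotically.

Each factor of $\Psi$ thus has energy at most $E-\frac12$. By the inductive hypothesis, $\Psi\in\Ran W^+\otimes\Ran W^+$.

\emph{The velocities lie on the correct sides of $w$.} Let $\Phi$ be a vector \eqref{HR} whose rightmost interval has its closure in $(w,\infty)$. For $y\in\cH$,
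\[
\ip{\Phi\otimes y}{\Psi}=\lim\ip{\Phi}{\alpha_t(X_{t,y})\Omega},
\]
where the slice $X_{t,y}$ is localized in $(-\infty,wt)$. Cut just to the left of the rightmost interval. The one-particle vector in that interval is orthogonal to $\Omega$, so the limit is $0$. The mirror argument applies to the other factor.

So $\Psi$ lies in the closed span of the vectors $\Phi_-\otimes\Phi_+$, where $\Phi_\pm$ are vectors \eqref{HR} with all intervals strictly to the left or to the right of $w$, respectively. Multiplying their creation operators defines an isometry $\mathcal J$ from this span into $\Ran W^+$. By Lemma \ref{cut}, $J_k^*(\Phi_-\otimes\Phi_+)\to\mathcal J(\Phi_-\otimes\Phi_+)$. Hence
\[
\ip{\mathcal J\Psi}{u}=\lim_k\ip{\Psi}{J_kF_1(t_k)\psi}=\|\Psi\|^2=\|u\|^2.
\]
Thus $u=\mathcal J\Psi\in\Ran W^+$.

\emph{Orthogonality removes the outgoing part.} Since $\psi\perp\Ran W^+$, we now have $\ip{\psi}{F_1(t)\psi}\to0$. The counterpart of $F_1$ on $\mathfrak F$ is a nonnegative function of commuting operators. By \eqref{Q}, it equals $1$ on configurations of energy at most $E+\frac14$ that have fragments on both sides of $w$ and none with $|v_j-w|<\eps$. So the weight of these configurations in $\sD_t\psi$ tends to $0$.

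Next let $g\ge0$ be smooth, with $g=0$ for $|v|\le\frac32$ and $g=1$ for $|v|\ge2$. By \eqref{far} and the density of local vectors, $\e[g](t)\psi\to0$. So the weight of the configurations with some $|v_j|>2$ tends to $0$ as well.

Finally, take $\eps=\min(\eta,1)/(4E+4)$. If at most $E+1$ points of $[-2,2]$ have diameter greater than $\eta$, they are separated by an empty interval $(w-\eps,w+\eps)$ with $w\in\eps\mathbb Z\cap[-2,2]$. There are finitely many such $w$, and the lemma follows.
\end{proof}

\subsection{Step 2: The masses at which the pressure can vanish}
Call $\xi\in\R^2$ \emph{critical} if, for every $\eps>0$, there is a unit vector $u\in\cH'$ with energy-momentum spectrum within $\eps$ of $\xi$ and $\ip{u}{\sigma_0u}\le\eps$. It suffices to find such a vector with $\sigma_\tau$ in place of $\sigma_0$, for any $\tau$, since one of its time translates then works.

The next lemma plays the role of the Mourre estimate \cite{Mo}. Its second half is related to the characterization of one-particle states by Enss \cite{En75}.

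\begin{lemma}\label{crit}
Let $\xi$ be critical. Then either its mass is an eigenvalue of $M$, or $\xi$ is a sum of at least two parallel critical points. Consequently, the masses of critical points form a countable set.
\end{lemma}

\begin{proof}
Masses of parallel vectors add, and every critical mass is at least $1$. So the first statement implies that every critical mass is a finite sum of eigenvalues of $M$, and the second follows.

Suppose that $\xi$ is not a sum of the stated kind. Take unit vectors $u_k\in\cH'$ with spectra shrinking to $\xi$ and $\limsup\ip{u_k}{\sigma_0u_k}\le0$. The same inequality then holds for each fixed $\sigma_\tau$. In this proof, $E$ denotes a bound for the energies of the $u_k$.

\emph{There is only one fragment.} We claim that for each $\eps>0$,
\begin{equation}\label{single}
\|1(n\ne1)\sD u_k\|\le\eps\quad\text{for all large $\ell$ and $k$, and all }R.
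\end{equation}
Otherwise \eqref{single} fails along a sequence with $\ell,k\to\infty$. Pass to a subsequence along which the joint distribution of $n$ and the $(H_j,P_j)$ in $u_k'$ converges weakly. The limit is carried by configurations of total energy-momentum $\xi$, and it gives positive weight to $n\ge2$.

For each fixed $\tau$, Theorem \ref{dec} gives
\begin{equation}\label{sum}
\limsup_k\Big\langle u_k',\Big(\sum_j\sigma_\tau^{(j)}+\mathbb K\Big)u'_k\Big\rangle\le0,\qquad \mathbb K=\sum_j\frac{P_j^2}{H_j}-\frac{\bP^2}{\bH}.
\end{equation}
The function $\mathbb K$ is nonnegative and vanishes only on parallel configurations. By Proposition \ref{press}, letting $\tau\to\infty$ shows that $\ip{u'_k}{\mathbb Ku'_k}\to0$. So the support of the limit contains a parallel configuration $(\xi_1,\dots,\xi_m)$ with $m\ge2$ and sum $\xi$.

Fix $j$. Let $b_1^2+b_2^2=1$ be a smooth partition of unity on $\R^2$, with $b_1$ supported close to $\xi_j$ and $b_1(\xi_j)=1$. The vectors $\Psi_k=b_1(H_j,P_j)1(n=m)u_k'$ have norms bounded below. Insert the partition in the corresponding term of \eqref{sum}, using \eqref{comm}, and bound all other terms below by Proposition \ref{press}. This gives
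\[
\limsup_k\ip{\Psi_k}{\sigma_\tau^{(j)}\Psi_k}\lesssim\tau^{-\delta}.
\]
So some eigenvector of the reduced density matrix of $\Psi_k$ in the $j$th factor has spectrum in $\supp b_1$ and internal pressure at most $O(\tau^{-\delta})$. Thus every $\xi_j$ is critical. This contradiction proves \eqref{single}.

\emph{A single fragment is compact up to translation.} Fix a small $\eps$ and an $\ell\ge1/\eps$ for which \eqref{single} holds. Let $\Lambda=\ell^{11}$. For $c\in\Lambda\mathbb Z$ with $|c|\le R-3\Lambda$, put
\[
g_c(x)=(1-|x-c|/\Lambda)_+,\qquad \varphi_c=\e(g_c)u_k.
\]
As $R\to\infty$ we have $\sum_c\varphi_c\to Hu_k$. Choose $R$, depending on $k$, so that $\|\sum_c\varphi_c\|\ge\frac9{10}$.

Let $u''=1(n=1)u_k'$ and $d_c=\|\sD\varphi_c-g_c(x_1)\bH u''\|$. Apply \eqref{use} to $\e(\sum_c\pm g_c)$ and average the squared estimate over the signs. With \eqref{single}, this gives $\sum_cd_c^2\lesssim\eps^2$. Taking all signs positive gives $\|\sum_cg_c(x_1)\bH u''\|\ge\frac9{10}-O(\eps)$. At most two of the $g_c$ are nonzero at any point, so for small $\eps$,
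\[
\tfrac14\le\sum_c\|\varphi_c\|^2\lesssim1.
\]

Let $\tilde g_c$ vanish for $|x-c|\le\Lambda$, equal $1$ for $|x-c|\ge2\Lambda$, and be linear in between. Since $\tilde g_cg_c=0$, applying \eqref{use} to $\varphi_c$ gives $\|\e(\tilde g_c)\varphi_c\|\lesssim d_c+\eps\|\varphi_c\|$. By Lemma \ref{loc}, there is $X_c\in\cA((c-3\Lambda,c+3\Lambda))$ with
\[
\|X_c\|\le2\|\varphi_c\|,\qquad \|\varphi_c-1_{E+1}X_c\Omega\|\lesssim d_c+\eps\|\varphi_c\|.
\]
The constants so far do not depend on $\eps$, $\ell$ or $k$.

By Lemma \ref{cpt}, there is a finite rank projection $\pi$ with $\|(1-\pi)1_{E+1}X\Omega\|\le\eps\|X\|$ for all $X\in\cA((-3\Lambda,3\Lambda))$. We may take its range to be spanned by orthonormal vectors $\zeta_i$ that have bounded energy and are smooth under boosts, since such vectors form a dense subspace. By (H4), the vectors $y_i=\e(g_0)\zeta_i\in\cH'$ are differentiable under boosts. If $\eps$ was chosen small enough, then for all large $k$,
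\begin{equation}\label{lower}
\tfrac18\le\sum_c\|\pi U(0,c)^*\varphi_c\|^2=\sum_i\sum_c|\ip{U(0,c)y_i}{u_k}|^2.
\end{equation}

\emph{The mass is an eigenvalue.} Let $\Delta_k$ be intervals that contain the mass spectrum of $u_k$ and shrink to the mass of $\xi$. In \eqref{lower} we may replace $y_i$ by $y=1_{\Delta_k}(M)y_i$.

Let $h_y(q)$ be the density of the spectral measure of $P$ in $y$. Then $\ip{U(0,c)y}{u_k}=\int e^{icq}b(q)\,dq$, where $b$ is supported in $[-E,E]$ and $|b|^2\le h_yh_{u_k}$. By Parseval's identity for Fourier series, the sum over $c$ is at most a constant times $\|h_y\|_\infty$. The constant depends on the fixed $\Lambda$, but not on $k$.

Diagonalize $M$ on $\mathcal K$. At fixed mass we have $dq=H\,d\theta$ with $H\ge1$. The one-dimensional Sobolev inequality in $\theta$, applied at each mass, gives
\[
\|h_y\|_\infty\le2\|1_{\Delta_k}(M)y_i\|\,\|\partial_\theta y_i\|.
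\]
If the mass of $\xi$ were not an eigenvalue of $M$, the right side would tend to $0$. This would contradict \eqref{lower}.
\end{proof}

\subsection{Step 3: $\cH_{\mathrm{sur}}=\{0\}$}
\begin{proof}[Proof of part \textup{(ii)} of Theorem \ref{main}]
Let $\psi\in\cH_{\mathrm{sur}}$ be a unit vector, and let $0\le\gamma\in C_c^\infty$ equal $1$ on $[-2,2]$. With respect to $\sD_t$,
\[
\alpha_t(\sigma_\tau)\go\sum_j\sigma_\tau^{(j)}+\min_{v\in\R}\sum_j\frac{(P_j-vH_j)^2}{H_j}.
\]
Take $v=v_1$ and compare with \eqref{Y}. On the range of $1_{E+1}\Pi_\eta$, the right side is at most $\mathbb Y_\gamma+O(\eta)$. Both operators commute with $\Pi_\eta$. Since $\eta$ is arbitrary, Lemma \ref{diag} gives
\[
\ip{\psi}{\alpha_t(\sigma_\tau)\psi}\le\ip{\psi}{Y_\gamma(t)\psi}+o(1).
\]
By Lemma \ref{pe}, the right side tends to $0$ along a sequence of times.

This applies to unit vectors of $\cH_{\mathrm{sur}}$ with arbitrarily small spectral support. So every point in the energy-momentum spectrum of $\cH_{\mathrm{sur}}$ is critical. By Lemma \ref{crit}, the spectrum of $M$ on $\cH_{\mathrm{sur}}$ is countable, and hence pure point. Thus $\cH_{\mathrm{sur}}\subset\cH_1\subset\Ran W^+$, which forces $\cH_{\mathrm{sur}}=\{0\}$.
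\end{proof}

\section{Examples}\label{ex}
The following comments illustrate the hypotheses and are not used in the proof.

\subsection{The free field and its even part}
The free massive scalar field is the model case. Its split property for wedges is proved in \cite{BL}. Condition (H5) reflects the fact that its particle number is bounded by the energy; compare \cite{Dy08}.

Now restrict the even part of its wedge algebra to the even part of Fock space. This theory keeps the mass gap, the split property and the stress-energy tensor, but $M$ has no eigenvalue on $\cH'$. So (H5) cannot be omitted. The algebras $\cA(I)$ of the even theory contain disorder operators, for which the region between two distant particles looks like a second vacuum.

\subsection{Interacting models}
Nothing in the proof restricts particle production or the formation of bound states. For a model such as $P(\varphi)_2$ in a single massive phase, Theorem \ref{main} reduces completeness at all energies to (H1)--(H5). None of these conditions concerns large times or requires an analysis of Bethe--Salpeter kernels. We leave their verification open.

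\appendix
\section{Properties of the Phase Space Observables}\label{app}
\subsection{Cuts}
We first show that the mass gap makes the split property quantitative. The energy filter below is of the kind used by Hastings \cite{Ha}. The passage from states to unitaries is that of Doplicher and Longo \cite{DL}.

\begin{proof}[Proof of Lemma \ref{cut}, except \eqref{avcut}]
By (H3), $\cH=\mathcal K_-\otimes\mathcal K_+$ with $\mathcal N=B(\mathcal K_-)\otimes1$. Let $\Sigma$ be the unitary on $\cH\otimes\cH$ that exchanges the two copies of $\mathcal K_+$. Then $c=\ip{\Omega^\otimes}{\Sigma\Omega^\otimes}>0$, since $c$ is the trace of the square of a density matrix.

Conjugation by $\Sigma$ fixes operators localized in $(-\infty,0)$. It moves operators localized in $(d,\infty)$ to the other copy of $\cH$. So for $|t|\le r$, the operator $\Sigma\alpha_t(\Sigma)$ commutes with $X\otimes1$ for every
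\[
X\in\mathcal M=\cA((-\infty,-r)\cup(d+r,\infty)).
\]
Let $b$ be a real Schwartz function with integral $1$ and Fourier transform supported in $(-1,1)$. Put $Z=\int b(t)\Sigma\alpha_t(\Sigma)\,dt$. The mass gap gives $Z\Omega^\otimes=c\Sigma\Omega^\otimes$ and $Z^*\Sigma\Omega^\otimes=c\Omega^\otimes$. Therefore
\[
c\ip{\Sigma\Omega^\otimes}{(X\otimes1)\Sigma\Omega^\otimes}-c\,\omega(X)=\ip{\Sigma\Omega^\otimes}{[X\otimes1,Z]\Omega^\otimes}=O(r^{-\infty})\|X\|.
\]
By (H3), $\mathcal M$ is naturally isomorphic to the tensor product of its two half-line algebras; write the isomorphism as $X\mapsto X^\otimes$. The state defined by $\Sigma\Omega^\otimes$ is the product state. So $\|\omega-\omega\otimes\omega\|=O(r^{-\infty})$ on $\mathcal M$.

By (H2), for large $r$ the vector $\Omega$ is cyclic and separating for $\mathcal M$, and $\Omega^\otimes$ is cyclic and separating for the tensor product. We use the following fact \cite[Section 2.5.4]{BR}: a faithful normal state has a cyclic representative in the natural cone, and the squared distance between two representatives is at most the norm distance between the states. It gives a cyclic vector $\eta=\Omega^\otimes+O(r^{-\infty})$ that represents $\omega$. Then $VX\Omega=X^\otimes\eta$ defines the unitary for one cut, of length $\ell=d+2r$.

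Translating gives $V_a$. For several cuts, apply these unitaries from left to right, each time to the last factor.
\end{proof}

Lemma \ref{cpt} is the Haag--Swieca property. That it follows from the split property is known \cite{BDL}, and we include a short proof.

\begin{proof}[Proof of Lemma \ref{cpt}]
By weak compactness, it suffices to show that $1_EA_k\Omega\to0$ for every bounded, weakly null sequence $A_k\in\cA(I)$. For $B$ localized far to the right of $I$, we have $\omega(A_k^*B)=\ip{\eta}{(A_k^*\otimes B)\eta}$ with $\eta$ as above. Approximate $\eta$ by finite sums of product vectors. This shows that $\omega(A_k^*B)\to0$ uniformly in $\|B\|\le1$.

So $\ip{A_k\Omega}{U(z)A_k\Omega}\to0$ for $z$ in an open set. Any vague limit of the spectral measures of $A_k\Omega$ is supported in the forward cone, and its Fourier transform vanishes on that open set. By the edge-of-the-wedge theorem, the limit is zero.
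\end{proof}

\subsection{Counting excitations}
A cut at $[a,a+\ell]$ defines a type I factor $V_a^*(B(\cH)\otimes1)V_a$ between $\cA((-\infty,a))$ and $\cA((-\infty,a+\ell))$. For $I=(a,b)$, the cuts at $[a-\ell,a]$ and $[b,b+\ell]$ therefore give a factorization
\[
\cH=\mathcal K_-\otimes\mathcal K_I\otimes\mathcal K_+,\qquad \cA(I)\subset B(\mathcal K_I)\subset\cA(I^\ell).
\]
By Lemma \ref{cut}, there are rank one projections on $\mathcal K_-$ and $\mathcal K_+$ that fix $\Omega$ up to $O(\ell^{-\infty})$. Applying both to $\Omega$ gives a product vector. So there is a rank one projection $q_I$ on $\mathcal K_I$ with $q_I\Omega=\Omega+O(\ell^{-\infty})$. Put $n_I=1-q_I$. We record two properties.

\begin{enumerate}[label=(q\arabic*)]
\item If $A\in\cA(I)$, then $\|Aq_I\|\le\|A\Omega\|+O(\ell^{-\infty})\|A\|$. This holds because $q_IA^*Aq_I$ is a multiple of $q_I$.
\item Let $I_j$ be polynomially many intervals at mutual distance more than $2\ell$, and let $\|u\|=1$. Then there is $X\in\cA(\R\setminus\bigcup\overline{I_j})$ with $\|X\|\le2$ and
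\[
\|u-X\Omega\|\le\Big(\sum_j\|n_{I_j}u\|^2\Big)^{1/2}+O(\ell^{-\infty}).
\]
Indeed, let $q=\prod q_{I_j}$, and take for $X$ the rank one operator on the remaining tensor factors with $Xq\Omega=qu$ and least norm.
\end{enumerate}

\begin{lemma}\label{count}
Let $I_j$ be at most $\ell^{301}$ bounded intervals at mutual distance at least $20\ell$. Then $\sum_j\|n_{I_j}u\|^2\lesssim\|u\|^2$ for $u\in\cH_E$.
\end{lemma}

\begin{proof}
Fix an integer $k\ge E+2$. We first prove the following statement.
\begin{quote}
$(*)$ For large $\ell$, no unit vector $y\in\cH_{E+1}$ satisfies $\|q_{L_j}y\|\le\ell^{-1}$ for $k$ bounded intervals $L_j$ at mutual distance at least $10\ell$.
\end{quote}
Suppose that $y$ does. Fix a small $\eps$ and then a large $r$. Let $n_*$ be the projection $n_{(-3r,3r)}$ constructed at scale $r$, so that $\omega(n_*)<\eps^2/2$. By (H5),
\[
\limsup_{\ell\to\infty}\ \sup_{u\in\cH_{E+1},\,\|u\|=1}\ \frac1\ell\int_0^\ell\ip{u}{\alpha_{(0,x)}(n_*)u}\,dx\le\omega(n_*),
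\]
because weak$^*$ limit points of the averaged states are translation invariant. So for large $\ell$, each gap between consecutive intervals $L_j^{2\ell}$ contains a point $a$ with $\|\alpha_{(0,a)}(n_*)y\|\le\eps$.

By (q2) at scale $r$, we have $y=X\Omega+O(\eps)$, with $\|X\|\le2$ and $X$ localized at distance $3r$ from these points. Let $V$ cut at the intervals $[a,a+r]$. For $|t|\le r$ we have $V\alpha_t(X)V^*=\alpha_t(X^\otimes)$, so
\[
Ve^{itH}y=e^{it\bH}Vy+O(\eps).
\]
Fix $b\in C_c^\infty((-1,E+2))$ equal to $1$ on $[0,E+1]$. Fourier inversion gives $Vy=b(\bH)Vy+O(\eps)$ if $r$ is large.

On the other hand, $\|q_{L_j}^{(j)}Vy\|=\|q_{L_j}y\|\le\ell^{-1}$, and so $P_\Omega^{(j)}Vy=O(\ell^{-1})$ for each of the $k$ factors. Up to $O(\ell^{-1})$, then, $Vy$ has energy at least $k\ge E+2$, where $b$ vanishes. This is a contradiction for small $\eps$ and large $\ell$, and $(*)$ follows.

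Now let $b\ge0$ be a Schwartz function with integral $1$ and Fourier transform supported in $[-1/k,1/k]$. Put
\[
Z_j=\int_{|t|\le\ell}b(t)\,\alpha_t(n_{I_j^{2\ell}})\,dt\in\cA(L_j),\qquad L_j=I_j^{4\ell}.
\]
These operators commute, and $0\le Z_j\le1$. For $|t|\le\ell$ we have $\alpha_{-t}(n_{I_j})\in\cA(I_j^{2\ell})$. Applying (q1) to this operator and to $Z_j$ gives
\[
n_{I_j}\le Z_j+O(\ell^{-\infty}),\qquad \|q_{L_j}Z_j\|=O(\ell^{-\infty}).
\]
Let $u\in\cH_E$ be a unit vector, and let $y=Z_{j_1}\cdots Z_{j_k}u$ with distinct indices. Up to $O(\ell^{-\infty})$, this vector lies in $\cH_{E+1}$ and is annihilated by each $q_{L_{j_i}}$. Applying $(*)$ to the normalization of $1_{E+1}y$ shows that $\|y\|=O(\ell^{-\infty})$.

Finally, numbers $z_j\in[0,1]$ satisfy
\[
\sum_jz_j\le k-1+\sum_{j_1<\dots<j_k}z_{j_1}\cdots z_{j_k}.
\]
Indeed, both sides are affine in each variable, and the inequality holds when all $z_j\in\{0,1\}$. Apply it to the $Z_j$. The last sum has polynomially many terms, so $\sum_j\ip{u}{Z_ju}\le k$ for large $\ell$.
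\end{proof}

For the rest of the appendix, $C$ may also denote $\alpha_t(\e)$, $\alpha_t(\p)$ or $\alpha_t(\s)$ with $|t|\le\ell/2$. Then \eqref{al} and \eqref{far} hold uniformly for $r\ge\ell$.

Let $|g|\le1$ be supported in an interval $I$ of length at most $6\ell$. By \eqref{al} and (q1), for unit vectors $u,y$ of bounded energy,
\begin{equation}\label{nCn}
|\ip{y}{C(g)u}|\lesssim\ell^2\|n_{I^\ell}y\|\,\|n_{I^\ell}u\|+O(\ell^{-\infty}).
\end{equation}
Sum this over intervals of length $\ell$, divided into $30$ well separated families. Lemma \ref{count} then gives the preliminary bound
\begin{equation}\label{crude}
\|C(g)1_E\|\lesssim\ell^2\qquad\text{if }|g|\le1\text{ and }\supp g\subset[-2\ell^{300},2\ell^{300}].
\end{equation}

\subsection{Cutting at one scale}
Let $L=100\ell^{10}$. For $0\le i<\ell^9$, let $V^i$ cut at all intervals $[a,a+\ell]$ with $a\in100\ell i+L\mathbb Z$ and $|a|\le\ell^{300}$. These points $a$ divide $\R$ into \emph{boxes} $B$, namely intervals of length $L$ and two half-lines. Define the isometry
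\[
\sV=\ell^{-9/2}\bigoplus_iV^i.
\]
Expanding each factor as $\mathbb C\Omega\oplus\cH'$ makes its target a direct sum of tensor powers of $\cH'$. Each fragment is attached to a box. Let $\mathbb U(z)$ denote the translations on the target.

\begin{lemma}\label{step}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $|t|+|x|\le\ell$, we have $\|(\sV U(t,x)-\mathbb U(t,x)\sV)1_E\|\lesssim\ell^{-9/2}$. Consequently, for $f\in C_c^\infty(\R^2)$, and locally uniformly in $E$,
\[
\|(\sV f(H,P)-f(\bH,\bP)\sV)1_E\|+\|(1-1_{E+\ell^{-1/2}})\sV1_E\|\lesssim\ell^{-4}.
\]
\item Let $g$ and $g_B$ be bounded by $1$ and supported in $[-2\ell^{300},2\ell^{300}]$, with $g_B=g$ on $B$. Then
\[
\Big\|1_E\Big(\sV C(g)-\sum_BC(g_B)^{(B)}\sV\Big)1_E\Big\|\lesssim\ell^{-2}.
\]
Once Proposition \ref{L1} is known, the condition on the supports may be dropped.
\end{enumerate}
\end{lemma}

\begin{proof}
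Let $u\in\cH_E$ be a unit vector. Put $\epsilon_i^2=\sum_a\|n_{(a-4\ell,a+4\ell)}u\|^2$, summed over the cuts of $V^i$. Lemma \ref{count} applies to the cuts of all the $V^i$ together, so
\begin{equation}\label{mean}
\ell^{-9}\sum_i\epsilon_i^2\lesssim\ell^{-9}.
\end{equation}
By (q2), there is $X_i$ with $\|X_i\|\le2$, localized at distance $4\ell$ from the points $a$ of $V^i$, such that
\begin{equation}\label{Xi}
\|u-X_i\Omega\|+\|V^iu-X_i^\otimes\Omega^\otimes\|\le2\epsilon_i+O(\ell^{-\infty}).
\end{equation}

(a) For the stated $z=(t,x)$, the operator $\alpha_z(X_i)$ is still localized away from the cuts. So $V^iU(z)X_i\Omega=\mathbb U(z)X_i^\otimes\Omega^\otimes+O(\ell^{-\infty})$, and the first estimate follows from \eqref{mean}. The others follow by Fourier inversion. For the last one, use a function of the energy that equals $1$ on $[0,E]$ and drops to $0$ over a distance $\ell^{-1/2}$. Its Fourier transform has $L^1$ norm $O(\ell^{1/2})$, of which only $O(\ell^{-\infty})$ lies outside $[-\ell,\ell]$.

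The same argument, with one cut for each $i$, proves \eqref{avcut}.

(b) Fix $i$. Write $g=g^{\mathrm{near}}+\sum_Bg_B^\circ$. Here $g^{\mathrm{near}}$ is the restriction of $g$ to the points within $3\ell$ of some $a$, and $g_B^\circ$ is its restriction to the rest of $B$. There are three errors.

First, \eqref{nCn} and Lemma \ref{count} give $\|C(g^{\mathrm{near}})u\|\lesssim\ell^2\epsilon_i+O(\ell^{-\infty})$.

Second, $1_E(V^iC(g_B^\circ)-C(g_B^\circ)^{(B)}V^i)1_E=O(\ell^{-\infty})$. To see this, replace $C_x$ by $C_x^{[r]}$, where $r$ is the distance from $x$ to the cuts. The replacement is intertwined exactly.

Third, let $Z=1_E\sum_BC(g_B-g_B^\circ)^{(B)}$. Each summand has at most $E$ fragments, so $\|Z\|\lesssim\ell^2$ by \eqref{crude}. The function $g_B-g_B^\circ$ vanishes within distance $\ell$ of the part of $B$ where $X_i$ is localized. Hence $ZX_i^\otimes\Omega^\otimes=O(\ell^{-\infty})$, as in \eqref{far}. By \eqref{Xi}, $\|ZV^iu\|\lesssim\ell^2\epsilon_i+O(\ell^{-\infty})$.

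Now use \eqref{mean}. The condition on the supports entered only through \eqref{crude}.
\end{proof}

\subsection{Iteration over scales}
Put $\ell_0=\ell$, $\ell_{i+1}=\ell_i^{20}$ and $L_i=100\ell_i^{10}$. An interval of length $L_{i+1}$ fits well inside the region that is cut at scale $\ell_i$.

\begin{proof}[Proof of Proposition \ref{L1}]
Fix a large $\ell_0$, and let $E_i=E+\sum_{j\ge i}\ell_j^{-1/2}$. Let $\beta_i<\infty$ be the least constant such that $\pm C(g)\le\beta_iH$ as forms on $\cH_{E_i}$, for all real $|g|\le1$ supported in an interval of length $L_i$.

Take such a $g$ for the length $L_{i+1}$, and a unit vector $u\in\cH_{E_{i+1}}\cap\cH'$. Apply Lemma \ref{step} at scale $\ell_i$, centered on the support of $g$, with $g_B=g1_B$. For $u'=1_{E_i}\sV u$ we find
\[
|\ip{u}{C(g)u}|\le\sum_B|\ip{u'}{C(g1_B)^{(B)}u'}|+O(\ell_i^{-2})\le\beta_i\ip{u'}{\bH u'}+O(\ell_i^{-2}).
\]
Also $\ip{u'}{\bH u'}=\ip{u}{Hu}+O(\ell_i^{-2})$ and $\ip{u}{Hu}\ge1$. Thus
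\[
\beta_{i+1}\le(1+O(\ell_i^{-2}))\beta_i+O(\ell_i^{-2}),
\]
and $\sup_i\beta_i<\infty$. Since $E$ is arbitrary and $C(g)\cH_E\subset\cH_{E+1}$, the form bound gives the norm bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
Choose $k\ge0$ with $\ell_k^{299}\ge R$, and apply $\sV$ at scale $\ell_k$. Then proceed for $i=k-1,\dots,0$. To each fragment with a bounded box, apply $\sV$ at scale $\ell_i$, centered on that box. Leave the other fragments unchanged. Let $\sD$ be the composition of these isometries.

Let $\pi_B$ be the nearest point map from $\R$ onto $\overline B$. We attach a function to each fragment, starting with $g$. When a fragment with function $\tilde g$ is cut, its descendant in the box $B$ receives $\tilde g\circ\pi_B$. At each stage, let $\mathbb A$ be the sum over the fragments of $C(\tilde g)^{(j)}$. By Proposition \ref{L1}, the hatted operators $\hat{\mathbb A}$ are bounded uniformly over the stages.

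At bounded total energy, one stage acts on each summand as a tensor product of a bounded number of isometries. So the first estimate of Lemma \ref{step}(a), and with it the other two, holds for the whole stage. So does Lemma \ref{step}(b). Combining them, the stage at scale $\ell_i$ intertwines consecutive operators $\hat{\mathbb A}$ up to $O(\ell_i^{-2})$ on energies at most $E+1$.

That stage also raises the energy by at most $\ell_i^{-1/2}$, apart from a remainder of norm $O(\ell_i^{-4})$. We have $\sum_i\ell_i^{-1/2}<1$. So a unit vector of $\cH_E$ enters the stage at scale $\ell_i$ with energy at most $E+1$, up to $O(\ell_{i+1}^{-4})$. Telescoping, for the final $\mathbb A$ we get
\[
\|(\sD\widehat{C(g)}-\hat{\mathbb A}\sD)1_E\|\lesssim\sum_i\ell_i^{-2}\lesssim\ell^{-2},
\]
uniformly in $k$. The same argument applies to $f(H,P)$.

A final fragment carries the function $g\circ\pi$, where $\pi$ is a composition of maps $\pi_B$. Let $x_j$ be any point in the range of $\pi$. There are three cases.
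\begin{itemize}
\item If the last box is bounded, the range has length at most $L_0$.
\item If it is a half-line from the first stage, $g$ is constant on the range.
\item If it is a half-line from a later stage, it misses the preceding box, and the range is a single point.
\end{itemize}
In each case $\|g\circ\pi-g(x_j)\|_\infty\lesssim\ell^{-1}$. By Proposition \ref{L1}, we may replace $C(g\circ\pi)$ by $g(x_j)C(\one)$. It remains to average over the time translates and use \eqref{cons}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{loc}]
Let $\|u\|=1$, and translate so that $0\in\partial G$. In the preceding proof we may then take $k=0$. Thus $\sD=\sV$, and each $x_j$ lies in its box.

On every box that meets $\R\setminus G$ we have $g=1$. Let $\Pi$ project onto the vacuum in all these boxes. Since $g\ge0$ and $H_j\ge1$, \eqref{use} gives
\[
\|(1-\Pi)\sV u\|\lesssim\|\e(g)u\|+\ell^{-1}.
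\]
By \eqref{mean}, there is an index $i$ for which $\|(1-\Pi)V^iu\|+\epsilon_i$ obeys the same bound. Let $X$ be the slice of $X_i$ by $\omega$ in these boxes. Then $X\in\cA(G)$, $\|X\|\le2$, and
\[
V^iX\Omega=\Pi X_i^\otimes\Omega^\otimes+O(\ell^{-\infty}).
\]
Since $V^i$ is unitary, the claim follows from \eqref{Xi}.
\end{proof}

\end{document}
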